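# The Bethe–Sommerfeld conjecture in a strip of arbitrary period and width

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dirichlet Schrödinger operator with a smooth periodic potential in a planar strip has finitely many spectral gaps. This was previously known only when the period is small compared with the width. We prove more: the number of propagating Bloch waves obeys the free Weyl law, with no exceptional energies. A gap forces right-moving and left-moving Floquet multipliers to pair off. We turn this into a problem on integer points near a quartic surface and solve it by the determinant method.

## 1. Introduction

Let $H=-\Delta+V$ act in $L^2(\mathbb R\times(0,d))$ with Dirichlet conditions, where $V(x,y)$ is real and $2T$-periodic in $x$. The Bethe–Sommerfeld conjecture for the strip asserts that $\sigma(H)$ has finitely many gaps.

**Previous results.** In $\mathbb R^n$, $n\ge2$, the conjecture holds for all smooth periodic potentials; see Parnovski [P] and the references there. In a strip there is only one quasimomentum to vary, and much less was known.

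- Beeken [Be] proved the conjecture for $T/d<1/16$.
- Borisov [Bo] proved it for $T/d<\xi_0\approx0.10121$, for all bounded periodic perturbations. For other ratios he reduced it to an unproved lower bound for certain oscillating series.

To my knowledge, Borisov's is the best previous result, even for smooth $V$.

**The new result.** Let $M(\lambda)$ be the number of propagating Bloch waves at energy $\lambda$. This is the sum, over $|z|=1$, of the dimensions of the spaces of Dirichlet solutions of
$$(-\Delta+V)u=\lambda u,\qquad u(x+2T,y)=z\,u(x,y).$$
By Floquet theory, $\lambda\in\sigma(H)$ if and only if $M(\lambda)>0$.

**Theorem 1.** *Let $T,d>0$ be arbitrary. Let $V\in C^\infty(\mathbb R\times[0,d])$ be real and $2T$-periodic in $x$. Then*
$$M(\lambda)=\Big(\frac{2d}{\pi}+o(1)\Big)\sqrt\lambda\qquad(\lambda\to+\infty).$$
*In particular, $\sigma(H)$ contains a half-line and has finitely many gaps.*

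This settles the conjecture in the Dirichlet strip for smooth potentials, with no smallness or Diophantine condition on $T/d$. Unlike [Bo], we do not treat perturbations that are merely bounded, and we give no explicit bound for the last gap.

**The idea.** Korotyaev [K, Theorem 1.3] studied periodic Dirac systems with $N$ channels. In a gap all multipliers must leave the unit circle, and they can do so only by colliding in pairs. His asymptotics show that such a complete pairing at arbitrarily high energies requires $\nu_1+\nu_N=\nu_2+\nu_{N-1}=\cdots$, where $\nu_1<\dots<\nu_N$ are the channel shifts. If this identity fails, there are finitely many gaps. See [CK, V] for matrix Schrödinger operators.

We apply this pairing obstruction to the strip, which has about $d\sqrt\lambda/\pi$ open channels. For period $2\pi$ the free multipliers are $e^{\pm2\pi if(m)}$, where $f(m)=\sqrt{\lambda-\pi^2m^2/d^2}$. A pair is then an approximate integer solution of $f(m_1)+f(m_2)=n$, and we show that there are too few solutions.

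Smoothness and convexity of $f$ would not suffice for this. For a prime $q\equiv1\pmod4$, the numbers $m^2/q$ with $1\le m<q/2$ pair off perfectly modulo $1$.

**Notation.** By scaling and adding a constant, assume that $T=\pi$ and that $V$ has mean zero. Put
$$\lambda=\rho^2,\quad \beta=\pi/d,\quad b=\beta^2,\quad W=\rho/\beta,\quad f(z)=\sqrt{\rho^2-bz^2},\quad \varepsilon=10^{-4}.$$
Fix $\theta\in(0,1/4)$ and let $\mathcal J=[\theta W,(1-\theta)W]$. Throughout, $\rho$ is large. Implied constants may depend on $d,V,\theta$, but not on $\rho$.

## 2. Counting pairs

**Proposition 2.** *There is an absolute integer $A\ge 20$ with the following property. For $i=1,2$ let $z_i\in\mathcal J$. Let $\kappa_i$ be holomorphic in $|z-z_i|<\rho^{1-\varepsilon}$ and real on the real axis, with $|\kappa_i-f|\le\rho^{-3+\varepsilon}$. Put $I_i=[z_i-\rho^{1-2\varepsilon},z_i+\rho^{1-2\varepsilon}]$. Then the set*
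$$X=\{(m_1,m_2,n)\in\mathbb Z^3:\ m_i\in I_i,\ |\kappa_1(m_1)+\kappa_2(m_2)-n|\le\rho^{-A}\}$$
*has $O_{b,\theta}(\rho^{1-5\varepsilon})$ elements.*

### 2.1. Tools

Write $\operatorname{ht}P$ for the largest absolute value of a coefficient of a polynomial $P$. We use four published theorems.

**(W)** (Walsh [W, Theorem 1.3], refining work of Heath-Brown and Salberger.) Let $\Phi\in\mathbb Z[x_0,\dots,x_3]$ be a primitive irreducible form of degree $g$. There is an integer form, not divisible by $\Phi$, that vanishes at all rational points of $\Phi=0$ of height at most $B$ and has degree
$$\ll_g 1+B^{3/(2\sqrt g)}(1+\log\operatorname{ht}\Phi)(\operatorname{ht}\Phi)^{-1/(2g^{3/2})}.$$

**(BCN)** ([BCN, Theorem 2].) An irreducible curve of degree $e$ in $\mathbb A^3_{\mathbb Q}$ has $\ll e^2B^{1/e}(\log B)^{O(1)}$ integer points in $[-B,B]^3$, for $B>2$. The constants are absolute.

**(A)** (Andrews [A].) A convex lattice polytope in $\mathbb R^n$ of volume $v>0$ has $O_n(v^{(n-1)/(n+1)})$ vertices.

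**(M)** (Mahler's transference theorem [C, Ch. VIII].) If a symmetric convex body $Z\subset\mathbb R^3$ contains no nonzero integer point, then three linearly independent integer linear forms are bounded by $6$ on $Z$.

We also use standard uniform facts about semialgebraic sets of bounded complexity [YC]. Such a set has $O(1)$ components, and its boundary has bounded complexity and empty interior. If it has dimension at most one, it is a union of $O(1)$ points and $O(1)$ smooth semialgebraic arcs along which the coordinates of the position and of the unit tangent are monotone.

**Lemma 3.** *Let $G\in\mathbb Z[x_1,x_2,x_3]$ be primitive and irreducible, of degree $g\ge4$. Let $h$ be the height of its top-degree part. Let $Y\subset\mathbb Z^3\cap[-B,B]^3$ be a set of zeros of $G$ with no three collinear. Then, uniformly in the coefficients of $G$,*
$$|Y|\ll_g B^{0.95}\quad(g\ge5),\qquad |Y|\ll B^{o(1)}\big(B^{1/2}+Bh^{-1/18}\big)\quad(g=4).$$

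*Proof.* We use a rescaling device of Ellenberg and Venkatesh [EV]. Choose a prime $p\in[B+g,2(B+g)]$. After a translation by a vector in $\{0,\dots,g\}^3$, we may assume $p\nmid G(0)$.

The form $\Phi(x_0,x)=x_0^gG(px/x_0)$ is primitive and irreducible, and $\operatorname{ht}\Phi\ge p^gh$. It vanishes at the points $(p:y)$, $y\in Y$, which have height at most $p$. By (W) and Bézout's theorem, $Y$ lies on a union of irreducible curves of total degree
$$\delta\ll_g1+B^{1/\sqrt g}\,h^{-1/(2g^{3/2})}\log(Bh)\ll_g B^{1/2}\log B.$$
A line contains at most two points of $Y$. For $e\ge2$ we have $eB^{1/e}\ll e+B^{1/2}\log B$. So (BCN) gives $|Y|\ll\delta B^{1/2+o(1)}$. Both claims follow, since $1/2+1/\sqrt5<0.95$. ∎

### 2.2. Proof of Proposition 2

Every point of $X$ is within $O(\rho^{-3+\varepsilon})$ of the surface
$$S=\{(x,y,f(x)+f(y)):\ x\in I_1,\ y\in I_2\}.$$
On $I_1$ and $I_2$ we have $f\asymp\rho$, $-f'\asymp1$ and $-f''\asymp\rho^{-1}$.

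Distinct points of $X$ have distinct projections $(m_1,m_2)$. Hence any two distinct points of $X$ satisfy
$$n'-n-\sum_{i=1}^2f'(m_i)(m_i'-m_i)\le-c\rho^{-1}+O(\rho^{-3+\varepsilon})<0.$$
So every point of $X$ is a vertex of the convex hull of $X$. In particular, no three are collinear.

**Step 1: $X$ lies on an algebraic surface of bounded degree.** This is the argument of Bombieri and Pila [BP]. Put $D=128\varepsilon^{-2}$, $N=8D/\varepsilon$ and $A=8D$. Consider the real polynomials of degree less than $D$ in each of three variables, with the Euclidean norm on coefficients. This space has dimension $s=D^3=2N^2$.

For $P$ of norm one, $P(x,y,\kappa_1(x)+\kappa_2(y))$ is $O(\rho^{3D})$ on the product of the two discs. Vanishing to order $N$ at $(z_1,z_2)$ imposes at most $N^2=s/2$ real linear conditions. If these hold, the Schwarz lemma shows that on $X$
$$|P|\ll\rho^{3D}(\rho^{-\varepsilon N}+\rho^{-A})\ll\rho^{-5D}.$$

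Evaluate the $s$ monomials at any $s$ points of $X$. An orthogonal change of basis shows that the determinant is $O(\rho^{3Ds/2-5Ds/2})$. It is an integer, so it is zero. Therefore a nonzero integer polynomial of degree at most $3D$ vanishes on $X$.

It suffices to bound $X_G=X\cap\{G=0\}$ for each primitive irreducible factor $G$ of this polynomial. Let $g=\deg G$. Lemma 3 settles the case $g\ge5$, so assume $g\le4$.

**Step 2: restriction to $S$.** Put $\|P\|=\operatorname{ht}P(\rho\,\cdot)$. The minimal polynomial of $f(x)+f(y)$ over $\mathbb R(x,y)$ is
$$F=\prod_{\pm,\pm}\big(n\pm f(x)\pm f(y)\big)=n^4+2bn^2(x^2+y^2)+b^2(x^2-y^2)^2-4\rho^2n^2,$$
because $f(x)$ and $f(y)$ generate a biquadratic extension. So the polynomials vanishing on $S$ are the multiples of $F$.

Substitute $x=2Wt/(1+t^2)$, so that $f(x)=\rho(1-t^2)/(1+t^2)$. Express $y$ through $t'$ in the same way. On our range, $t,t'\in(0,1)$ and $dx/dt\asymp dy/dt'\asymp\rho$. The function
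$$G^\flat(t,t')=(1+t^2)^g(1+t'^2)^g\,G(x,y,f(x)+f(y))$$
is a polynomial of degree at most $2g$ in each variable. The linear map $G(\rho\,\cdot)\mapsto G^\flat$ does not depend on $\rho$, and we have just found its kernel. Hence
$$\|G\|\ll\operatorname{ht}G^\flat\quad(g\le3),\qquad \min_{\mu\in\mathbb R}\|G-\mu F\|\ll\operatorname{ht}G^\flat\quad(g=4).\tag{1}$$

**Step 3: the case $g\le3$.** By (1), the parameters of the points of $X_G$ lie in
$$\Omega=\{(t,t')\in[0,1]^2:\ |G^\flat|\le C\rho^{-4+\varepsilon}\operatorname{ht}G^\flat\}.$$
A one-variable polynomial $p$ of degree at most $6$ satisfies $\int_0^1|p|^{-0.16}\ll(\operatorname{ht}p)^{-0.16}$. This follows by factoring $p$ and using Hölder's inequality. Applying it in each variable in turn gives
$$\operatorname{area}\Omega\ll\rho^{0.16(-4+\varepsilon)}\le\rho^{-0.6}.$$

Take a grid of mesh $\rho^{-0.6}$. Then $O(\rho^{0.6})$ cells lie inside $\Omega$, and $O(\rho^{0.6})$ cells meet its semialgebraic boundary.

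The points of $X_G$ over one cell form a set of diameter $O(\rho^{0.4})$. They lie within $O(\rho^{-0.2})$ of a tangent plane of $S$, so their convex hull has volume $O(\rho^{0.6})$. If they are not coplanar, (A) bounds their number by $O(\rho^{0.3})$. If they are coplanar, project their plane injectively to a coordinate plane. Then (A) in dimension two gives $O(\rho^{0.8/3})$. Thus $|X_G|\ll\rho^{0.9}$.

**Step 4: the case $g=4$.** Put $\gamma=1/100$. Let $p_i$ be the Taylor polynomial of $\kappa_i$ at $z_i$ of degree $12/\varepsilon$. Then $p_i-\kappa_i=O(\rho^{-11})$ on $I_i$. So $X_G$ projects into
$$\Omega=\{(x,y)\in I_1\times I_2:\ |G(x,y,p_1(x)+p_2(y))|\le\rho^{-10}\|G\|\},$$
a semialgebraic set of bounded complexity. There are two cases.

*Case (a): $\Omega$ contains no axis-parallel square of side $\rho^{1-\gamma}$.*

Put $r=\rho^{-\gamma/2}$ and $Q=r^{-1/5}$. Lift $\partial\Omega$ to $S$ and scale by $\rho^{-1}$. This gives a semialgebraic set $\Gamma\subset\rho^{-1}S$ of dimension at most one. The set $\rho^{-1}X_G$ lies within $O(r^2)$ of $\Gamma$.

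Decompose $\Gamma$ into points and arcs as in §2.1. Call a point of an arc *special* if its unit tangent $e$ satisfies $|q\times e|\le rQ$ for some $q\in\mathbb Z^3$ with $0<|q|\le Q$. Call the $O(1)$ points of the decomposition special too.

For a fixed $q$ and a fixed arc, the special points form $O(1)$ components. Along one component the tangent varies by $O(rQ)$. So each chord of the component makes an angle $O(rQ)$ with the tangent plane of $\rho^{-1}S$ at an endpoint. By uniform convexity, this angle is $\gg$ the length of the chord. Each component therefore has diameter $O(rQ)$.

The points of $X_G$ that scale to within $O(r^2)$ of a special point thus lie in $O(Q^3)$ cubes of side $O(\rho rQ)$. By Lemma 3 their number is
$$\ll\rho^{1+o(1)}rQ^4=\rho^{1+o(1)}r^{1/5}.$$

Next cut the arcs into $O(1/r)$ pieces of length at most $r$, on each of which the tangent varies by at most $r$. Take a piece containing a nonspecial point, with tangent $e$. The body
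$$Z=\{v:\ |v|\le Q,\ |v\times e|\le rQ\}$$
contains no nonzero integer point. Differences $v$ of points of $X_G$ attached to this piece satisfy $|v|\ll\rho r$ and $|v\times e|\ll\rho r^2$. So they lie in $O(\rho r/Q)\,Z$.

By (M), an injective affine map with integer coefficients sends these points into a cube of side $O(\rho r/Q)$. The images lie on an irreducible quartic over $\mathbb Q$, and no three are collinear. By Lemma 3, all such pieces together contribute $\ll r^{-1}(\rho r/Q)^{1+o(1)}=\rho^{1+o(1)}r^{1/5}$.

In Case (a), therefore, $|X_G|\ll\rho^{1-\gamma/10+o(1)}\ll\rho^{1-5\varepsilon}$.

*Case (b): $\Omega$ contains such a square $\Sigma$.*

Over $\Sigma$ we have $|G^\flat|\ll\rho^{-4+\varepsilon}\|G\|$. Since $G^\flat$ has degree at most $8$ in each variable, interpolation gives $\operatorname{ht}G^\flat\ll\rho^{16\gamma-4+\varepsilon}\|G\|$. By (1), some real $\mu$ satisfies
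$$\|G-\mu F\|\ll\rho^{17\gamma-4}\|G\|.$$
It follows that $\|G\|\asymp|\mu|\rho^4$. Each coefficient of degree $j$ in $G-\mu F$ is then $O(|\mu|\rho^{17\gamma-j})$. In particular, the top-degree part of $G$ has height $h\asymp|\mu|$.

If $h\ge\rho^\gamma$, Lemma 3 gives $|X_G|\ll\rho^{1-\gamma/18+o(1)}\ll\rho^{1-5\varepsilon}$.

Suppose now that $h<\rho^\gamma$. The nonconstant coefficients of $G$ are integers within $o(1)$ of those of $\mu F$. Hence
$$G=c_0n^4+c_1n^2(x^2+y^2)+c_2(x^2-y^2)^2-c_3n^2+c_4,\qquad c_j\in\mathbb Z,$$
and we may assume $c_0>0$. The integer $c_1^2-4c_0c_2$ is $O(\rho^{19\gamma-4})$, so it is zero. Put
$$\tilde b=\frac{c_1}{2c_0},\qquad\tilde f(z)=\Big(\frac{c_3}{4c_0}-\tilde bz^2\Big)^{1/2}.$$
Then $\tilde b>0$, $\tilde f=f+O(\rho^{17\gamma-3})$ on $I_1\cup I_2$, and
$$G=c_0\prod_{\pm,\pm}\big(n\pm\tilde f(x)\pm\tilde f(y)\big)+c_4.\tag{2}$$

We claim that $c_4=0$. Write $u=\tilde f(x)$, $v=\tilde f(y)$ and
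$$w(x,y)=(p_1(x)-u)+(p_2(y)-v)=O(\rho^{17\gamma-3}).$$
At $n=p_1(x)+p_2(y)$, the product in (2) equals $8uv(u+v)w+O(\rho^2w^2)$. The definition of $\Omega$ therefore gives
$$w=-\frac{c_4}{8c_0}\,\frac1{uv(u+v)}+O(\rho^{-6})\qquad\text{on }\Sigma.$$
Take the alternating sum over the four corners of $\Sigma$. The left side gives zero, since $w$ is a function of $x$ plus a function of $y$. On the right, $\partial_x\partial_y[uv(u+v)]^{-1}$ is positive and $\asymp\rho^{-5}$. So $|c_4|c_0^{-1}\rho^{-3-2\gamma}\ll\rho^{-6}$. Thus $|c_4|\ll\rho^{3\gamma-3}$, and $c_4=0$.

At points of $X_G$, three of the factors in (2) are $\asymp\rho$. Hence $n=\tilde f(m_1)+\tilde f(m_2)$ exactly. Then
$$\tilde f(m_1)-\tilde f(m_2)=\tilde b(m_2^2-m_1^2)/n$$
is rational, and so is each $\tilde f(m_i)$. The identity
$$(2c_0\tilde f(m_i))^2+2c_0c_1m_i^2=c_0c_3$$
shows that $2c_0\tilde f(m_i)$ is an integer.

Uniformly in the integer $a\ge1$, a positive integer $R$ has $R^{o(1)}$ representations as $u^2+am^2$. Indeed, each one is an integer of norm $R$ in $\mathbb Q(\sqrt{-a})$. This field has at most six units, and no more ideals of norm $R$ than $R$ has divisors. Since $c_0c_3\ll\rho^3$, we get $|X_G|\ll\rho^{o(1)}$. This proves Proposition 2. ∎

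## 3. Approximate Bloch waves

Let $D_x=-i\partial_x$. On $(\mathbb R/2\pi\mathbb Z)\times(0,d)$, with Dirichlet conditions, put
$$H^0(k)=(D_x+k)^2-\partial_y^2,\qquad H(k)=H^0(k)+V.$$
Then $M(\lambda)=\sum_{k\in[0,1)}\dim\ker(H(k)-\lambda)$. The orthonormal basis $e_{n,m}=(\pi d)^{-1/2}e^{inx}\sin\beta my$ diagonalizes $H^0(k)$, with eigenvalues $(n+k)^2+bm^2$.

Put
$$\tau=\rho^{-A-2},\qquad J=\rho^{\varepsilon/13}.$$
Let $V_J$ be the part of $V$ with harmonics $e^{ijx}$, $|j|\le J$, and let $H_J(k)=H^0(k)+V_J$. Each derivative of $V_J$ is bounded uniformly in $J$, and $\|V-V_J\|_\infty=O(\rho^{-\infty})$.

The next lemma is a version of the usual nonresonant expansion (compare [P]), adapted to the boundary.

**Lemma 4.** *There are a set $\mathcal G\subset\mathcal J\cap\mathbb Z$, omitting only $o(\rho)$ of these integers, and a function $\kappa$ with the following properties.*

1. *$\kappa$ is holomorphic on the union of the discs $|z-m|<\rho^{1-\varepsilon}$, $m\in\mathcal G$. It is real on the real axis, and $|\kappa-f|\le\rho^{-3+\varepsilon}$.*
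2. *Let $m\in\mathcal G$. For either sign write $\pm\kappa(m)=n+k$, with $n\in\mathbb Z$ and $k\in[0,1)$. Then some $\psi$ in the domain of $H(k)$, whose $x$-frequencies are all $n+O(J)$, satisfies*
$$\|\psi-e_{n,m}\|\le\rho^{-1+\varepsilon},\qquad\|(H_J(k)-\lambda)\psi\|\le\tau^2.$$

*Proof.* Let $N=3A$ and $\omega_m=f(m)/(\beta m)$. Define $\mathcal G$ by the conditions
$$|e^{2idj\omega_m}-1|\ge2J^{-2}\qquad(1\le j\le NJ).$$
The excluded values of $\omega$ form $O(J^2)$ intervals of total length $O(1/J)$. Since $-d\omega_m/dm\asymp\rho^{-1}$, only $O(\rho/J+J^2)=o(\rho)$ integers are excluded.

Let $\mathcal D$ be the set of $(\xi,\eta)\in\mathbb C^2$ at distance less than $\rho J^{-4}$ from some $(f(m),\beta m)$, $m\in\mathcal G$. On $\mathcal D$, the ratio $\omega=\xi/\eta$ satisfies $|e^{2idj\omega}-1|\ge J^{-2}$ and $\operatorname{Im}(j\omega)=o(1)$ for $1\le|j|\le NJ$.

*The transport equation.* Work on the torus $(\mathbb R/2\pi\mathbb Z)\times(\mathbb R/2d\mathbb Z)$. Consider trigonometric polynomials in $x$ whose coefficients are smooth on each of $[-d,0]$ and $[0,d]$, with jumps allowed. All derivatives are taken on the two halves separately. Let $\langle u\rangle$ denote the mean, and put
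$$\|u\|_s=\max_{|\alpha|\le s}J^{-|\alpha|}\sup|\partial^\alpha u|,\qquad \mathcal T=2i(\xi\partial_x+\eta\partial_y).$$
Extend $V_J$ evenly in $y$. The extension is continuous.

If $u$ has degree at most $NJ$ and mean zero, then $\mathcal Ta=u$ has a unique *continuous* solution of mean zero and the same degree. For $j\ne0$ its $j$-th harmonic is
$$\hat a(j,y)=\frac1{2i\eta\,(e^{2idj\omega}-1)}\int_0^{2d}e^{ij\omega t}\,\hat u(j,y+t)\,dt.$$
For $j=0$ one takes a primitive. Estimating $y$-derivatives from the equation itself, we get $\|a\|_s\ll_sJ^3\rho^{-1}\|u\|_s$.

*The expansion.* Put $a_0=1$. For $0\le l<N$ define $E_l$, and a continuous $a_{l+1}$ of mean zero, by
$$E_l=\langle(-\Delta+V_J)a_l\rangle,\qquad \mathcal Ta_{l+1}=(-\Delta+V_J)a_l-\sum_{i=0}^lE_ia_{l-i}.$$
The right side of the last equation has mean zero. By induction, $a_l$ has degree at most $lJ$, everything is holomorphic on $\mathcal D$, and
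$$\|a_l\|_s\ll_s(J^5/\rho)^l,\qquad |E_l|\ll J^2(J^5/\rho)^l.$$

We have $E_0=\langle V_J\rangle=0$. Since $\mathcal Ta_1=V_J$ is continuous, $a_1$ is $C^1$ on the torus. Hence $\langle\Delta a_1\rangle=0$ and $\langle V_Ja_1\rangle=\frac12\langle\mathcal T(a_1^2)\rangle=0$. So $E_1=0$ as well.

Put $a=\sum_{l\le N}a_l$ and $E=\sum_{l<N}E_l$. Then $E=O(J^{12}\rho^{-2})$, and
$$(-\mathcal T-\Delta+V_J-E)a=(-\Delta+V_J)a_N-\sum_{\substack{i<N,\ l\le N\\ i+l\ge N}}E_ia_l=O(\rho^{-1}\tau^2).$$

*Folding back to the strip.* Let $\xi$ be real and $\eta=\beta m$. For $0\le y\le d$ put
$$\Psi=e^{i\xi x}\big(e^{i\eta y}a(x,y)-e^{-i\eta y}a(x,-y)\big)=2ie^{i\xi x}\sin\eta y+O(J^5/\rho).$$
This function is smooth on the closed strip. It vanishes at $y=0$ and $y=d$, because $a$ is continuous on the torus. Moreover,
$$(-\Delta+V_J-\xi^2-\eta^2-E)\Psi=O(\rho^{-1}\tau^2).\tag{3}$$
Self-adjointness gives $\operatorname{Im}E=O(\rho^{-1}\tau^2)$ at these points. So (3) remains true with $E$ replaced by
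$$E^\sharp(\xi,\eta)=\tfrac12\big(E(\xi,\eta)+\overline{E(\bar\xi,\bar\eta)}\big).$$

For $z$ in the stated discs, Rouché's theorem shows that
$$\xi^2+bz^2+E^\sharp(\xi,\beta z)=\lambda$$
has exactly one root $\xi=\kappa(z)$ in $|\xi-f(z)|<1$. This root is holomorphic in $z$ and real for real $z$, and $\kappa-f=O(J^{12}\rho^{-3})$. This proves part 1.

For part 2, set $\xi=\kappa(m)$ and let $\psi$ be a constant multiple of $e^{-ikx}\Psi$ or $e^{-ikx}\overline\Psi$, according to the sign. ∎

## 4. Separating the two directions of motion

Put $\Lambda_m=\lambda-bm^2$. Let $m_*\ge1$ minimize $|\Lambda_m|$, and write $\Lambda=\Lambda_{m_*}$. Then $|\Lambda_m|\gg\rho$ for $m\ne m_*$.

Take $K=\lfloor\rho^{1/4}\rfloor$ if $|\Lambda|\le\rho^{3/8}$, and $K=\lfloor\rho^{1/8}\rfloor$ otherwise. In both cases
$$|(n+k)^2-\Lambda_m|\ge\rho^{1/4}\qquad(K/2\le|n|\le2K,\ \ k\in[0,1],\ \ m\ge1).\tag{4}$$
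Let $H_+(k)$, $H_\circ(k)$ and $H_-(k)$ be the compressions of $H_J(k)$ to the $x$-frequencies $n>K$, $|n|\le K$ and $n<-K$. Let $H'(k)$ be their direct sum. Write $\mathcal N(k,E)$, $\mathcal N'(k,E)$ and $\mathcal N_\pm(k,E)$ for the numbers of eigenvalues $\le E$ of $H(k)$, $H'(k)$ and $H_\pm(k)$.

**Lemma 5.** *For $k\in[0,1]$,*
$$\mathcal N'(k,\lambda-\tau)\le\mathcal N(k,\lambda)\le\mathcal N'(k,\lambda+\tau).$$

*Proof.* Let $\Pi_j$ project onto the frequencies with $\big||n|-K\big|\le jJ$. The operator $R=H_J(k)-H'(k)$ is uniformly bounded, and $R=\Pi_1R\Pi_1$.

Let $u$ be a normalized eigenfunction of $H'(k)+tR$, $0\le t\le1$, with eigenvalue in $[\lambda-1,\lambda+1]$. The operator $H'(k)+tR-H^0(k)$ is uniformly bounded and changes frequencies by at most $J$. So (4) gives
$$\|\Pi_ju\|\ll\rho^{-1/4}\|\Pi_{j+1}u\|\qquad(jJ\le K/2).$$
Since $K/J\to\infty$, iteration yields $\langle Ru,u\rangle=O(\rho^{-\infty})$.

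The ordered eigenvalues of $H'(k)+tR$ are continuous and piecewise analytic in $t$, with derivatives of the form $\langle Ru,u\rangle$. They therefore move at speed $O(\rho^{-\infty})$ while in $[\lambda-1,\lambda+1]$. Finally, $\|H(k)-H_J(k)\|=O(\rho^{-\infty})$. ∎

**Lemma 6.** *Every sequence $\lambda\to\infty$ has a subsequence, and a finite set $\mathcal Z\subset[0,1]$, with the following property. For each compact interval $I\subset(0,1)\setminus\mathcal Z$, along the subsequence,*
$$\liminf\ \min_{k\in I}\operatorname{dist}(\lambda,\sigma(H_\circ(k)))>0.$$

*Proof.* The free eigenvalues with $|n|\le K$ and $m\ne m_*$ are at distance $\gg\rho$ from $\lambda$. Pass to a subsequence on which $\Lambda$ converges in $[-\infty,\infty]$.

If $\Lambda\to-\infty$, take $\mathcal Z=\emptyset$. If $\Lambda\to+\infty$, arrange also that $\sqrt\Lambda\to\alpha$ modulo $1$, and let $\mathcal Z$ consist of the points congruent to $\pm\alpha$. In both cases $\min_n|(n+k)^2-\Lambda|\to\infty$ uniformly on $I$. The claim follows because $V_J$ is bounded.

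Suppose $\Lambda\to\Lambda_\infty\in\mathbb R$. Put $V_0(x)=d^{-1}\int_0^dV\,dy$. Let $\mathcal Z$ be the set of $k\in[0,1]$ for which $\Lambda_\infty$ is an eigenvalue of $(D_x+k)^2+V_0$ on the circle. This set is finite, because Hill's equation has at most two multipliers.

If the claim fails, there are $k\to k_\infty\in I$ and normalized eigenfunctions $u$ of $H_\circ(k)$ with eigenvalues $\lambda+o(1)$. Since $\|(H^0(k)-\lambda)u\|=O(1)$, we have in $L^2$
$$u=\phi(x)\sqrt{2/d}\,\sin\beta m_*y+O(1/\rho).$$
Also $\frac2d\int_0^dV_J\sin^2(\beta m_*y)\,dy\to V_0$ uniformly. Hence, in $L^2$,
$$(D_x+k)^2\phi+P_K(V_0\phi)-\Lambda_\infty\phi\to0,$$
where $P_K$ projects onto $|n|\le K$. The functions $\phi$ are bounded in the Sobolev space $H^2$ of the circle. So a subsequence converges in $L^2$ to a normalized eigenfunction of $(D_x+k_\infty)^2+V_0$ with eigenvalue $\Lambda_\infty$. This contradicts $k_\infty\notin\mathcal Z$. ∎

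## 5. Proof of Theorem 1

We must show that $M(\lambda)/W\to2$.

### 5.1. The lower bound

Take any sequence $\lambda\to\infty$. Pass to a subsequence and fix an interval $I$ as in Lemma 6. For $U\subset I$ define
$$\mu(U)=\sum_{k\in U}\dim\ker(H(k)-\lambda),\qquad\mu_\pm(U)=\sum_{k\in U}\dim\ker(H_\pm(k)-\lambda),$$
$$\nu_\pm(U)=\#\{m\in\mathcal G:\ \pm\kappa(m)\in U+\mathbb Z\}.$$
For $U=[s,t]$, write $U^r=[s-r,t+r]$.

By the min–max principle, the ordered eigenvalues of $H_+(k)$ increase with slope at least $1$ on $[0,1]$. Those of $H_-(k)$ decrease with slope at most $-1$.

**Total counts.** For each fixed integer $j\ne0$, van der Corput's second derivative estimate gives $\sum e^{2\pi ijf(m)}\ll_j\rho^{1/2}$ over any subinterval of $[1,(1-\theta)W]$. So $f(m)$ is asymptotically equidistributed modulo $1$ for $m\in\mathcal J$. Since $\theta$ is arbitrary in this estimate, the same holds for $1\le m\le W$. Consequently, for each fixed interval $U\subset I$,
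$$\nu_\pm(U)=\big((1-2\theta)|U|+o(1)\big)W,\qquad \mu_\pm(I)\le(|I|+o(1))W.\tag{5}$$

The first formula follows from Lemma 4. For the second, let $I=[k_1,k_2]$ and $C=\|V_J\|_\infty+1$. Comparison with the free eigenvalues gives
$$\mu_+(I)\le\#\{(n,m):\ n>K,\ (n+k_1)^2\le\Lambda_m+C,\ (n+k_2)^2>\Lambda_m-C\}.$$
The values $m>W-1$ contribute $O(1)$. For $m\le W-1$ there is at most one $n$, and its existence forces $f(m)$ to lie within $O(\rho^{-1/2})$ of $I+\mathbb Z$. Equidistribution gives the bound. The argument for $\mu_-$ is the same.

The next lemma shows that the approximate waves produce true crossings, with the right multiplicity.

**Lemma 7.** *If $U=[s,t]$, $|U|\ll\rho\tau$ and $U^{3\tau}\subset I$, then $\mu_\pm(U^{3\tau})\ge\nu_\pm(U)$.*

*Proof.* We treat the sign $+$; the other is its mirror image. On the frequencies $n>K$ put $\mathcal A=H_+(s)-\lambda$ and $\mathcal B=2(D_x+s)\ge1$. Then
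$$H_+(s+\sigma)-\lambda=\mathcal A+\sigma\mathcal B+\sigma^2.$$
Consider the Hilbert space with norm $\|u\|_{\mathcal B}=\|\mathcal B^{1/2}u\|$. In it, the quadratic form of $\mathcal A$ defines a semibounded self-adjoint operator $L$ with compact resolvent, which extends $\mathcal B^{-1}\mathcal A$. The number of negative eigenvalues of $\mathcal A+\sigma\mathcal B$ equals the number of eigenvalues of $L$ below $-\sigma$.

Lemma 4 supplies $\nu_+(U)=O(\rho)$ functions $\psi_i$, with frequencies above $K$ and quasimomenta $s+\sigma_i\in U$. They satisfy
$$\|(L+\sigma_i)\psi_i\|_{\mathcal B}\le\|(\mathcal A+\sigma_i\mathcal B)\psi_i\|\ll\rho^2\tau^2.$$
They are within $\rho^{-1+\varepsilon}$ of distinct basis vectors. So for $\sum|c_i|^2=1$, the function $\psi=\sum c_i\psi_i$ has $\|\psi\|_{\mathcal B}\ge\|\psi\|\ge1/2$.

The component of $\psi$ outside the spectral subspace of $L$ for $[-|U|-\tau,\tau]$ has $\mathcal B$-norm $O(\rho^{5/2}\tau)=o(1)$. Hence this subspace has dimension at least $\nu_+(U)$.

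Finally,
$$H_+(s-3\tau)-\lambda\le\mathcal A-2\tau\mathcal B,\qquad H_+(t+\tau)-\lambda\ge\mathcal A+(|U|+\tau)\mathcal B.$$
So at least $\nu_+(U)$ ordered eigenvalues of $H_+(k)$ reach $\lambda$ between $k=s-3\tau$ and $k=t+\tau$. ∎

We now state the pairing obstruction. A crossing can be removed only by a nearby crossing in the opposite direction.

**Lemma 8.** *If $U=[s,t]$ and $U^{3\tau}\subset I$, then $\mu(U^{3\tau})\ge\mu_\pm(U)-\mu_\mp(U^{3\tau})$.*

*Proof.* Put $k_1=s-2\tau$ and $k_2=t+2\tau$. By continuity of the eigenvalues and Lemma 5,
$$\mu(U^{3\tau})\ge\mathcal N(k_1,\lambda)-\mathcal N(k_2,\lambda)\ge\mathcal N'(k_1,\lambda-\tau)-\mathcal N'(k_2,\lambda+\tau).$$
By Lemma 6, the block $H_\circ$ contributes zero to the last difference. The slope bounds give
$$\mathcal N_+(k_1,\lambda-\tau)-\mathcal N_+(k_2,\lambda+\tau)\ge\mu_+(U),$$
$$\mathcal N_-(k_2,\lambda+\tau)-\mathcal N_-(k_1,\lambda-\tau)\le\mu_-(U^{3\tau}).$$
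This proves one inequality. Exchanging $k_1$ and $k_2$ proves the other. ∎

**Summing over clusters.** Consider the points $\pm\kappa(m)\bmod1$, $m\in\mathcal G$, that lie in $I$ at distance more than $6\tau$ from its ends. Split them into clusters at every spacing greater than $12\tau$. The convex hull $U$ of a cluster has length $O(\rho\tau)$. The intervals $\hat U=U^{6\tau}$ are disjoint and lie in $I$.

Opposite signs in one cluster give a pair $m_1,m_2\in\mathcal G$ with
$$\operatorname{dist}(\kappa(m_1)+\kappa(m_2),\mathbb Z)\le\rho^{-A}.$$
Cover $\mathcal G$ by $O(\rho^{2\varepsilon})$ intervals of radius $\rho^{1-2\varepsilon}$ centred in $\mathcal G$. Proposition 2, applied to each pair of intervals, gives
$$\sum_U\min(\nu_+(U),\nu_-(U))\ll\rho^{4\varepsilon}\rho^{1-5\varepsilon}=o(W).\tag{6}$$

Fix a cluster and write $\nu_\pm=\nu_\pm(U)$. By Lemma 7, the numbers $x_\pm=\mu_\pm(\hat U)-\nu_\pm$ are nonnegative. Lemma 8 applied to $U^{3\tau}$, together with Lemma 7, gives $\mu(\hat U)\ge\nu_\pm-\mu_\mp(\hat U)$. Hence
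$$\mu(\hat U)\ge|\nu_+-\nu_-|-x_+-x_-=2(\nu_++\nu_-)-2\min(\nu_+,\nu_-)-\mu_+(\hat U)-\mu_-(\hat U).$$
Summing over clusters and using (5) and (6), we obtain
$$\mu(I)\ge\big((2-8\theta)|I|-o(1)\big)W.$$

Finitely many disjoint intervals $I\subset(0,1)\setminus\mathcal Z$ can have total length arbitrarily close to $1$, and $\theta$ is arbitrarily small. So $\liminf M(\lambda)/W\ge2$ along the subsequence. The original sequence was arbitrary, so
$$\liminf_{\lambda\to\infty}M(\lambda)/W\ge2.$$
In particular, $\sigma(H)$ contains a half-line. Only finitely many bands meet the complementary half-line, so the number of gaps is finite.

### 5.2. The upper bound

Let $C=\|V\|_\infty+2$. Choose $t\in\{C,3C\}$ with $|\Lambda+t^2|\ge4C^2$. For large $\rho$ we then have $|\Lambda_m+t^2|\ge4C^2$ for all $m$.

On the lines $\operatorname{Im}k=\pm t$, the diagonal operator $H^0(k)-\lambda$ has entries $(u\pm it)^2-\Lambda_m$ with $u$ real. Their modulus is at least $2C$: use the imaginary part if $|u|\ge1$, and the real part otherwise. So $H^0(k)+sV-\lambda$ is invertible on these lines for $0\le s\le1$.

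For each $s$ this is a holomorphic Fredholm family in $k$. Its characteristic values in $|\operatorname{Im}k|<t$ are isolated. They are $1$-periodic together with their algebraic multiplicities.

Fix $s$ and take a rectangle of width $1$ between the two lines whose vertical sides avoid the characteristic values. By the operator Rouché theorem [GS], the total algebraic multiplicity inside it is unchanged under small changes of $s$. So the total multiplicity modulo $1$ does not depend on $s$.

At $s=0$ it equals $2\,\#\{m\ge1:\Lambda_m>-t^2\}=2W+O(1)$. The dimension of a kernel is at most the algebraic multiplicity. Therefore $M(\lambda)\le2W+O(1)$, and Theorem 1 is proved. ∎

## References

[A] G. E. Andrews, *A lower bound for the volume of strictly convex bodies with many boundary lattice points*, Trans. Amer. Math. Soc. 106 (1963).

[Be] C. B. E. Beeken, *Periodic Schrödinger operators in dimension two: constant magnetic fields and boundary value problems*, PhD thesis, University of Sussex, 2002. The result is quoted here from [Bo].

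[BCN] G. Binyamini, R. Cluckers, D. Novikov, *Bounds for rational points on algebraic curves, optimal in the degree, and dimension growth*, arXiv:2302.04209.

[Bo] D. I. Borisov, *Bethe–Sommerfeld conjecture for periodic Schrödinger operators in strip*, J. Math. Anal. Appl. 479 (2019); arXiv:1806.09292.

[BP] E. Bombieri, J. Pila, *The number of integral points on arcs and ovals*, Duke Math. J. 59 (1989).

[C] J. W. S. Cassels, *An Introduction to the Geometry of Numbers*, Springer, 1959.

[CK] D. Chelkak, E. Korotyaev, *Spectral estimates for Schrödinger operators with periodic matrix potentials on the real line*, Int. Math. Res. Not. (2006); arXiv:math/0508568.

[EV] J. Ellenberg, A. Venkatesh, *On uniform bounds for rational points on nonrational curves*, Int. Math. Res. Not. (2005).

[GS] I. C. Gohberg, E. I. Sigal, *An operator generalization of the logarithmic residue theorem and the theorem of Rouché*, Math. USSR-Sb. 13 (1971).

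[K] E. Korotyaev, *Spectral estimates for matrix-valued periodic Dirac operators*, arXiv preprint, December 2006.

[P] L. Parnovski, *Bethe–Sommerfeld conjecture*, Ann. Henri Poincaré 9 (2008); arXiv:0801.3096.

[V] O. A. Veliev, *On the bands of the Schrödinger operator with a matrix potential*, arXiv:2109.00999.

[W] M. N. Walsh, *Bounded rational points on curves*, Int. Math. Res. Not. (2015); arXiv:1308.0574.

[YC] Y. Yomdin, G. Comte, *Tame Geometry with Application in Smooth Analysis*, Lecture Notes in Math. 1834, Springer, 2004.
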